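\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Fisher--Hartwig asymptotics for symbols with jumps in both position and momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain the complete asymptotic expansion of the Fredholm determinant of an operator whose symbol is a step function of both position and momentum. There may be any number of jumps in each variable, and the values are arbitrary non-zero complex numbers. The expansion is a sum over all branches of the logarithm of the symbol, as conjectured by Protopopov, Gutman and Mirlin for Fermi gases with several edges. We also find the constant in every term. It consists of one Barnes function for each crossing of two jump lines, and a phase that is absent for Toeplitz determinants. The determinant is a tau function of the Jimbo--Miwa--M\^ori--Sato system of arbitrary rank. As an application we compute the entanglement entropy of several intervals in several Fermi seas, including its constant term.
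\end{abstract}

\section{Introduction}

Some notation is needed at the outset. Let $p,q\ge2$, and let $t_1<\dots<t_p$ and $\eps_1<\dots<\eps_q$ be real. The lines $x=t_j$ and $\xi=\eps_k$ cut the plane into cells $(t_j,t_{j+1})\times(\eps_k,\eps_{k+1})$, where $0\le j\le p$, $0\le k\le q$, $t_0=\eps_0=-\infty$ and $t_{p+1}=\eps_{q+1}=\infty$. Let $g(x,\xi)$ take a non-zero complex value $g_{jk}$ on this cell, with $g_{jk}=1$ if the cell is unbounded. We study, on $L^2(\mathbb R)$,
\begin{equation}\label{eq:D}
D(L)=\det(1+K),\qquad K(x,y)=\frac{L}{2\pi}\int\big(g(x,\xi)-1\big)e^{\ii L\xi(x-y)}\,d\xi .
\end{equation}
Write $g_{jk}=e^{2\pi\ii c_{jk}}$, with $c_{jk}=0$ on the unbounded cells. To the vertex $(t_j,\eps_k)$ we attach the numbers
\begin{equation}\label{eq:beta}
\begin{aligned}
\beta_{jk}&=c_{jk}-c_{j-1,k}-c_{j,k-1}+c_{j-1,k-1},\\
\bar c_{jk}&=\tfrac14\,(c_{jk}+c_{j-1,k}+c_{j,k-1}+c_{j-1,k-1}).
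\end{aligned}
\end{equation}
The map $c\mapsto\beta(c)$ is a bijection onto the $p\times q$ arrays with zero row and column sums, and it matches integer arrays with integer arrays. We put
\[
\beta\cdot\beta=\sum_{j,k}\beta_{jk}^2,\qquad
\omega(c)=\sum_{j,k}\beta_{jk}t_j\eps_k=\iint c\,dx\,d\xi .
\]

Chen and Pruessner \cite{CP} gave two reasons for studying weights with jumps, and both lead to \eqref{eq:D}. The first is the X-ray problem \cite{ND,BC}. There $x$ is time, $\xi$ is energy, and $g=1+(e^{2\ii\delta(x)}-1)n(\xi)$, where $\delta$ is the phase shift and $n$ is the occupation of the band. Switching the potential several times \cite{AY} gives several jumps in $x$, and a gas out of equilibrium \cite{GGM} gives several jumps in $\xi$. The second reason is the theory of convolution determinants with discontinuous symbols, begun by Jimbo, Miwa, M\^ori and Sato (JMMS) \cite{JMMS}.

Much is known when one of the two variables is confined to a single interval. The Hankel determinant of \cite{CP} was evaluated asymptotically in \cite{IK}, and general one-cut weights were treated in \cite{Ch1}. For Toeplitz determinants, the sum over dominant branches conjectured in \cite{BT} was proved in \cite{DIK}. Block symbols and circular beta ensembles are treated in \cite{BEV} and \cite{CMNN}. For \eqref{eq:D} itself, the case $p=2$ is a Wiener--Hopf determinant \cite{BW,Koz}, and $q=2$ is the generating function of the sine process \cite{Ch2}.

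When both $p$ and $q$ exceed $2$, the results known to us stop at the terms of order $L$ and $\ln L$ in trace formulae \cite{LW,Wi}. Protopopov, Gutman and Mirlin \cite{PGM} conjectured that such a determinant is a sum, over the branches of $\ln g$, of oscillating exponentials times powers of the distances between the jumps. We prove this for \eqref{eq:D}, to all orders, and we find the constants. With $G$ the Barnes function, define
\begin{equation}\label{eq:T}
\begin{aligned}
\cT(c)={}&e^{\ii L\omega(c)}\,L^{-\beta\cdot\beta/2}
\prod_{j<j'}(t_{j'}-t_j)^{\sum_k\beta_{jk}\beta_{j'k}}
\prod_{k<k'}(\eps_{k'}-\eps_k)^{\sum_j\beta_{jk}\beta_{jk'}}\\
&\times\prod_{j,k}e^{\ii\pi\beta_{jk}\bar c_{jk}}\,G(1-\beta_{jk}).
\end{aligned}
\end{equation}

\medskip\noindent\textbf{Theorem.} \emph{There are polynomials $P_0=1,P_1,P_2,\dots$ in the $\beta_{jk}$, $(t_j-t_{j'})^{-1}$ and $(\eps_k-\eps_{k'})^{-1}$ such that, for all non-zero complex values $g_{jk}$,
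\begin{equation}\label{eq:main}
D(L)\sim\sum_n\cT(c+n)\sum_{m\ge0}P_m\big(\beta(c+n)\big)L^{-m},\qquad L\to\infty .
\end{equation}
Here $n$ runs over the integer arrays on the bounded cells. The meaning is as follows. Given $M$ and a compact set of $c$, for every sufficiently large $N$ the sum over $\max|n_{jk}|\le N$, $m\le N$ differs from $D(L)$ by $O(L^{-M}|e^{\ii L\omega(c)}|)$, uniformly in $c$. The first correction is
\begin{equation}\label{eq:P1}
P_1=-\ii\sum_{j,k}\beta_{jk}\sum_{j'\ne j}\frac{\beta_{j'k}}{t_j-t_{j'}}\sum_{k'\ne k}\frac{\beta_{jk'}}{\eps_k-\eps_{k'}} .
\end{equation}}

The modulus of $e^{\ii L\omega}$ is the same on all branches, so the terms are ordered by $\frac12\re\,\beta\cdot\beta+m$. Branches that tie must be added, as in \cite{BT}.

If $p=2$ or $q=2$, the phases in \eqref{eq:T} cancel and the Barnes functions combine into the familiar pairs $G(1+\beta)G(1-\beta)$. For $p=q=2$ the series is the one proposed in \cite{IAC}. In general neither simplification occurs. For example, if the only non-zero entries of $c$ are $c_{11}$ and $c_{22}$, the total phase is $e^{\ii\pi c_{11}c_{22}/2}$, and the vertex shared by the two cells contributes $G(1-c_{11}-c_{22})$. We do not treat symbols that vanish on a cell, and we make no claim that the series converges.

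\medskip\noindent\textbf{Corollary.} \emph{Let $p$ and $q$ be even, and put $\Omega=(t_1,t_2)\cup(t_3,t_4)\cup\cdots$ and $\Omega'=(\eps_1,\eps_2)\cup(\eps_3,\eps_4)\cup\cdots$. Let $\lambda$ run over the eigenvalues of the kernel $\frac L{2\pi}\int_{\Omega'}e^{\ii L\xi(x-y)}d\xi$ on $L^2(\Omega)$. Then
\begin{equation}\label{eq:entropy}
-\sum_\lambda\big[\lambda\ln\lambda+(1-\lambda)\ln(1-\lambda)\big]
=\frac\ell3+\frac{pq}4\int_{\mathbb R}\frac{\ln|G(1+\ii s/2\pi)|}{\sinh^2(s/2)}\,ds+o(1),
\end{equation}
where
\[
\ell=\frac{pq}4\ln L-\frac q2\sum_{j<j'}(-1)^{j+j'}\ln(t_{j'}-t_j)-\frac p2\sum_{k<k'}(-1)^{k+k'}\ln(\eps_{k'}-\eps_k).
\]}

This extends the entropy formulae of \cite{JK,CFH}. Its lattice analogue was conjectured in \cite{AEF}.

The proof of the theorem starts from a Riemann--Hilbert problem. Until the end of Section~5, $c$ lies in a ball about $0$ so small that all $|\beta_{jk}|<1/8$ and $\sum|g_{jk}-1|<1$. Estimates are uniform on smaller balls. The restriction is removed in Section~6.

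Let $E=\diag(\eps_k)$ and $\one=(1,\dots,1)^T$. Let $\gamma_j$ be the column vector with entries $g_{jk}-g_{j,k-1}$, $1\le k\le q$. Then $\one^T\gamma_j=0$ and $\gamma_0=\gamma_p=0$. Carrying out the integral in \eqref{eq:D} gives
\[
K(x,y)=\frac{f(x)^Th(y)}{x-y},\qquad
f(x)=-\frac{e^{\ii LEx}\gamma_j}{2\pi\ii}\ \ (t_j<x<t_{j+1}),\qquad h(y)=e^{-\ii LEy}\one .
\]
Since $\|K\|<1$ for all $L\ge0$, the vector $\varphi=(1+K)^{-1}f$ exists. It is piecewise entire. Following \cite{IIKS}, set
\[
Y(z)=I+\int\frac{\varphi(x)h(x)^T}{x-z}\,dx=I+\frac{Y_1}z+\frac{Y_2}{z^2}+\cdots,\qquad
\Psi(z)=Y(z)e^{\ii LEz}.
\]
The boundary values satisfy $Y_\pm f=f-K\varphi=\varphi$, and therefore
\begin{equation}\label{eq:jump}
\Psi_+=\Psi_-J_j\quad\text{on }(t_j,t_{j+1}),\qquad J_j=I-\gamma_j\one^T .
\end{equation}
The singularities at the $t_j$ are at most logarithmic and $\det J_j=1$, so $\det Y=1$. Because $\partial_LK(x,y)=\ii f(x)^TEh(y)$, we have
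\begin{equation}\label{eq:H}
H:=\partial_L\ln D=-\ii\tr(EY_1).
\end{equation}

The jumps factor into triangular matrices. Put
\[
(M_j^+)_{kl}=g_{jl}\delta_{kl}+(\gamma_j)_k1_{k>l},\qquad
(M_j^-)_{kl}=g_{j,l-1}\delta_{kl}-(\gamma_j)_k1_{k<l}.
\]
Each column of $M_j^+$ sums to $1$, which gives
\begin{equation}\label{eq:factor}
J_jM_j^+=M_j^- .
\end{equation}
From now on, the sign in $M_j^\pm$ is that of the imaginary part of the argument. By \eqref{eq:factor}, $\Psi M_j^\pm$ is holomorphic in the whole strip $t_j<\re z<t_{j+1}$.

\section{Symbol with one jump in position}

Near a single $t_j$, the jump conditions can be solved by a Laplace transform. This is an instance of the duality described in \cite{HI}. Fix $j$, write $\beta_k=\beta_{jk}$, and let $b=(\beta_1,\dots,\beta_q)^T$ and $B=\diag(\beta_k)$. With principal branches, the function
\[
w(\xi)=\prod_k(\xi-\eps_k)^{-\beta_k}
\]
is holomorphic off $[\eps_1,\eps_q]$ and equals $1$ at infinity. Since $\sum_{l\le k}\beta_l=c_{jk}-c_{j-1,k}$, we have on the real line
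\[
\frac{w(\xi+\ii0)}{g(t_j+0,\xi)}=\frac{w(\xi-\ii0)}{g(t_j-0,\xi)}=:\rho(\xi).
\]
Define the $q\times q$ matrix
\begin{equation}\label{eq:psi}
\psi_{kl}(\zeta)=-\beta_k\int_{\eps_l}^{\pm\infty}\frac{e^{\ii\zeta\xi}\rho(\xi)}{\xi-\eps_k}\,d\xi,\qquad\pm\im\zeta>0 .
\end{equation}
The integral converges at $\xi=\eps_k$ when $\re\beta_k<0$, and is otherwise defined by analytic continuation. The prefactor removes its pole at $\beta_k=0$. By analyticity, each identity below need only be checked where its integrals converge.

Summation by parts over the intervals $(\eps_k,\eps_{k+1})$ gives
\begin{equation}\label{eq:X}
(\psi M_j^\pm)_{kl}=-\beta_k\int_{\eps_l}^{\pm\infty}\frac{e^{\ii\zeta\xi}\,w(\xi+\ii0)}{\xi-\eps_k}\,d\xi .
\end{equation}
The same formula holds for $\psi M_{j-1}^\pm$ with $w(\xi-\ii0)$. Rotating the path in \eqref{eq:X} into the upper half-plane shows that the two signs define one function, holomorphic for $|\arg\zeta|<\pi$. Rotation into the lower half-plane shows likewise that $\psi M_{j-1}^\pm$ is holomorphic for $0<\arg\zeta<2\pi$. By \eqref{eq:factor}, $\psi$ has the jump $J_j$ for $\zeta>0$ and the jump $J_{j-1}$ for $\zeta<0$. The rotated integrals also show that $\psi=O(|\ln|\zeta||)$ at the origin.

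Let $w_l^\pm=\prod_{k\ne l}(\eps_l-\eps_k\pm\ii0)^{-\beta_k}$, and note that
\begin{equation}\label{eq:wpm}
w_l^+/g_{jl}=w_l^-/g_{j-1,l}.
\end{equation}
As $\zeta\to\infty$, Watson's lemma gives, uniformly in the closed half-planes,
\begin{equation}\label{eq:watson}
\begin{aligned}
\psi M_j^\pm&=\Xi(\zeta)\diag\big(\Gamma(1-\beta_l)w_l^+\big)(-\ii\zeta)^Be^{\ii E\zeta},&&\re\zeta\ge0,\\
\psi M_{j-1}^\pm&=\Xi(\zeta)\diag\big(\Gamma(1-\beta_l)w_l^-\big)(-\ii\zeta)^Be^{\ii E\zeta},&&\re\zeta\le0 .
\end{aligned}
\end{equation}
The power is the principal one, and $\Xi\sim I+\Xi_1\zeta^{-1}+\Xi_2\zeta^{-2}+\cdots$ has the same expansion in both lines. Its coefficients come from Taylor coefficients at $\eps_l$ and from the ratios $\Gamma(a+1-\beta_l)/\Gamma(1-\beta_l)$. They are polynomials in the $\beta_k$ and $(\eps_k-\eps_l)^{-1}$. In particular,
\begin{equation}\label{eq:Xi1}
(\Xi_1)_{ll}=\ii\sum_{k\ne l}\frac{\beta_k\beta_l}{\eps_l-\eps_k},\qquad
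-\ii\tr(E\Xi_1)=-\frac12\sum_k\beta_k^2 .
\end{equation}

Now differentiate \eqref{eq:X} on the rotated path. Use $\xi/(\xi-\eps_k)=1+\eps_k/(\xi-\eps_k)$ and $w'=-\sum_k\beta_kw/(\xi-\eps_k)$, and integrate by parts. The result is
\begin{equation}\label{eq:locODE}
\psi'=\Big(\ii E+\frac{b\one^T}\zeta\Big)\psi .
\end{equation}
Hence $\det\psi$ is a multiple of $e^{\ii\zeta\tr E}$, and the multiple is non-zero by \eqref{eq:watson}.

We also need two values at the origin. The matrix
\[
U_j(\zeta)=I+\frac1{2\pi\ii}\big[\gamma_j\ln(-\zeta)-\gamma_{j-1}\ln\zeta\big]\one^T
\]
has the same jumps as $\psi$. It fixes $\gamma_j$ and $\gamma_{j-1}$, and $\one^TU_j=\one^T$. Thus $\psi U_j^{-1}$ is holomorphic and invertible at $0$, and we claim that
\begin{equation}\label{eq:origin}
\lim_{\zeta\to0}\psi(\zeta)\frac{\gamma_j-\gamma_{j-1}}{2\pi\ii}=b,\qquad
\lim_{\zeta\to0}\one^T\psi(\zeta)^{-1}=\one^T .
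\end{equation}
By summation by parts, the $k$th entry of the first limit is
\[
-\frac{\beta_k}{2\pi\ii}\int_{\eps_1}^{\eps_q}\frac{w(\xi+\ii0)-w(\xi-\ii0)}{\xi-\eps_k}\,d\xi=\beta_k ,
\]
as one sees by expanding the contour to infinity. The product of the two limits is the residue of $\psi'\psi^{-1}$, which is $b\one^T$ by \eqref{eq:locODE}. This gives the second limit when $b\ne0$, and then always by continuity in $c$.

\section{Derivative with respect to $L$ and the JMMS system}

The product $\Psi(z)U_j(z-t_j)^{-1}$ is holomorphic and invertible at $t_j$. We may therefore define
\begin{equation}\label{eq:uv}
u_j=\lim_{z\to t_j}\Psi(z)\frac{\gamma_j-\gamma_{j-1}}{2\pi\ii},\qquad
v_j^T=\lim_{z\to t_j}\one^T\Psi(z)^{-1},\qquad A=\sum_ju_jv_j^T .
\end{equation}
A dot will denote $\partial_L$. The jumps \eqref{eq:jump} and the matrices $U_j$ do not depend on $L$, and the jumps are constant in $z$. Liouville's theorem then gives
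\begin{equation}\label{eq:lax}
\Psi'\Psi^{-1}=\ii LE+\sum_j\frac{u_jv_j^T}{z-t_j},\qquad
\dot\Psi\Psi^{-1}=\ii Ez+\ii[Y_1,E].
\end{equation}
Expanding the first equation at infinity, we find
\[
A=\ii L[Y_1,E],\qquad\sum_jt_ju_jv_j^T=-Y_1+\ii L[Y_2,E]-AY_1 .
\]
The first relation implies $\ii\tr(EAY_1)=\tr A^2/(2L)$. Multiply the second by $\ii E$, take the trace, and use \eqref{eq:H}. This yields
\begin{equation}\label{eq:ham}
H=\ii\sum_jt_j\,v_j^TEu_j+\frac{\tr A^2}{2L}.
\end{equation}
The second equation in \eqref{eq:lax}, evaluated at $t_j$, reads
\begin{equation}\label{eq:jmms}
\dot u_j=\Big(\ii t_jE+\frac AL\Big)u_j=\frac{\partial H}{\partial v_j},\qquad
\dot v_j^T=-v_j^T\Big(\ii t_jE+\frac AL\Big)=-\frac{\partial H}{\partial u_j}.
\end{equation}
This is the scaling flow of the JMMS system \cite{JMMS,HI}.

To reach the constant term we use the classical action, as in \cite{BIP}. Let $\partial$ be a derivative with respect to one of the $c_{jk}$. From \eqref{eq:ham} and \eqref{eq:jmms},
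\[
\frac d{dL}\sum_jv_j^T\partial u_j=\partial\Big(\sum_jv_j^T\dot u_j-H\Big)=\partial\,\frac{\tr A^2}{2L},
\]
and
\[
\frac d{dL}(\ln D-LH)=-L\dot H=\frac{\tr A^2}{2L}.
\]
All these quantities are analytic at $L=0$. At that point $K=0$, $u_j=(\gamma_j-\gamma_{j-1})/2\pi\ii$ and $v_j=\one$, so $v_j^T\partial u_j=0$. Integrating from $0$, we obtain the exact identity
\begin{equation}\label{eq:action}
\partial\ln D=\partial(LH)+\sum_jv_j^T\partial u_j .
\end{equation}

\section{Asymptotics for small jumps}

We now apply the Deift--Zhou method \cite{De}. Let $S(z)$ be the diagonal matrix with entries $\prod_j(z-t_j)^{\beta_{jk}}$. In the strip $t_j<\re z<t_{j+1}$, let $S_j$ be $S$ times the diagonal part of $M_j^\pm$. Since $\sum_{j'\le j}\beta_{j'k}=c_{jk}-c_{j,k-1}$, the matrix $S_j$ is holomorphic in that strip.

Fix small disjoint discs about the $t_j$. We write $\psi^{(j)}$, $\Xi^{(j)}$ and $b_j$ for the objects of Section~2. Define diagonal matrices $\Lambda_j$ and $\mu_j(z)$ by
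\begin{equation}\label{eq:Lambda}
\begin{aligned}
\Lambda_{jk}&=\frac{e^{\ii Lt_j\eps_k+2\pi\ii\bar c_{jk}}L^{-\beta_{jk}}}{\Gamma(1-\beta_{jk})}
\prod_{j'\ne j}|t_j-t_{j'}|^{\beta_{j'k}}\prod_{k'\ne k}|\eps_k-\eps_{k'}|^{\beta_{jk'}},\\
\mu_{jk}(z)&=\prod_{j'\ne j}\Big(\frac{z-t_{j'}}{t_j-t_{j'}}\Big)^{\beta_{j'k}} .
\end{aligned}
\end{equation}
They are chosen so that, with $\zeta=L(z-t_j)$, in the right half of the $j$th disc
\begin{equation}\label{eq:match}
\Lambda_j\mu_j(z)\diag\big(\Gamma(1-\beta_{jk})w_k^+\big)(-\ii\zeta)^Be^{\ii E\zeta}=S_j(z)e^{\ii LEz}.
\end{equation}
Indeed, in the upper quadrant the phases to be matched add up to
\[
\ii\pi\Big(2c_{jk}+\sum_{j'>j}\beta_{j'k}+\sum_{k'>k}\beta_{jk'}+\tfrac12\beta_{jk}\Big)=2\pi\ii\,\bar c_{jk},
\]
and both sides of \eqref{eq:match} are holomorphic in the half-disc. By \eqref{eq:wpm}, the same identity holds in the left half with $w_k^-$ and $S_{j-1}$.

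Set
\[
R=\begin{cases}
\Psi M_j^\pm e^{-\ii LEz}S_j^{-1}&\text{in the $j$th strip, outside the discs},\\[2pt]
\Psi\,\psi^{(j)}(\zeta)^{-1}\big(\Lambda_j\mu_j\big)^{-1}&\text{in the $j$th disc}.
\end{cases}
\]
Inside a disc the jumps cancel and the logarithmic singularity is removable, so $R$ is holomorphic there. Also $R=I+R_1/z+\cdots$ at infinity. On the lines $\re z=t_j$ outside the discs, the jump of $R$ is triangular with unit diagonal, and its other entries are $O(e^{-\kappa L|\im z|})$ for some $\kappa>0$. On the $j$th circle, \eqref{eq:watson} and \eqref{eq:match} give
\begin{equation}\label{eq:Rjump}
R_{\rm out}=R_{\rm in}\,\mu_j\Phi_j\mu_j^{-1},\qquad
\Phi_j=\Lambda_j\,\Xi^{(j)}\big(L(z-t_j)\big)\Lambda_j^{-1}.
\end{equation}
Since $\Lambda_{jk}^{\pm1}=O(L^{1/8})$, this jump is $I+O(L^{-3/4})$.

We use the standard small-norm theorem \cite{De}. If the jump on a fixed contour is $I+O(\eta)$ in $L^1\cap L^\infty$, then the solution normalised at infinity is $I+O(\eta)$ away from the contour, and the first term of its Neumann series is accurate to $O(\eta^2)$. This gives
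\[
R(t_j)=I+O(L^{-3/4}),\qquad R_1=\frac1L\sum_j\Lambda_j\Xi_1^{(j)}\Lambda_j^{-1}+O(L^{-3/2}).
\]
By Cauchy's estimate in $c$, also $\partial R(t_j)=O(L^{-3/4})$. Comparing $R$ and $Y$ as $z\to+\infty$, and using \eqref{eq:H} and \eqref{eq:Xi1}, we find
\begin{equation}\label{eq:HR}
H=\ii\omega-\ii\tr(ER_1),\qquad LH=\ii L\omega-\tfrac12\beta\cdot\beta+O(L^{-1/2}).
\end{equation}
By \eqref{eq:origin} and \eqref{eq:uv}, $u_j=R(t_j)\Lambda_jb_j$ and $v_j^T=\one^T\Lambda_j^{-1}R(t_j)^{-1}$. As $\one^T\partial b_j=0$, it follows that
\begin{equation}\label{eq:vdu}
\sum_jv_j^T\partial u_j=\sum_{j,k}\beta_{jk}\,\partial\ln\Lambda_{jk}+O(L^{-1/2}).
\end{equation}

The sum on the right is an exact derivative. The powers in \eqref{eq:Lambda} integrate to the powers in \eqref{eq:T}. For the phase, observe that $\sum_j(a_j-a_{j-1})(a'_j+a'_{j-1})$ is antisymmetric in sequences $a,a'$ that vanish at both ends. The bilinear form $\sum\beta_{jk}(c)\,\bar c'_{jk}$ is a tensor product of two such forms, so it is symmetric. Hence
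\[
2\pi\ii\sum\beta_{jk}\,\partial\bar c_{jk}=\partial\Big(\ii\pi\sum\beta_{jk}\bar c_{jk}\Big).
\]
For the Gamma functions we use $(\ln G)'(1+z)=z(\ln\Gamma)'(1+z)-z+\frac12(\ln2\pi-1)$ and $\sum\beta_{jk}=0$. These give
\[
-\sum\beta_{jk}\,\partial\ln\Gamma(1-\beta_{jk})=\partial\Big(\sum\ln G(1-\beta_{jk})+\tfrac12\beta\cdot\beta\Big).
\]
Now integrate \eqref{eq:action} from $c=0$, where $D=1$ and $H=0$. The term $\frac12\beta\cdot\beta$ cancels against \eqref{eq:HR}, and we arrive at
\begin{equation}\label{eq:lead}
\ln D(L)=\ln\cT(c)+O(L^{-1/2}).
\end{equation}

\section{The sum over branches}

Iterating \eqref{eq:Rjump} expands $\ln D$ to all orders. However, this does not show that an oscillation $\Lambda^\nu=\prod\Lambda_{jk}^{\nu_{jk}}$ enters $D$ only from order $L^{-\nu\cdot\nu/2}$ onwards, and that is what we need. To prove it, we write the series as a determinant and expand in minors. This device is borrowed from \cite{GL}.

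We work with formal power series in $L^{-1}$ whose coefficients are Laurent polynomials in the $\Lambda_{jk}$. The \emph{order} of a term is its explicit power of $L^{-1}$. The dot acts through $\dot\Lambda_{jk}=(\ii t_j\eps_k-\beta_{jk}/L)\Lambda_{jk}$, and $\Xi^{(j)}$ now stands for its series.

Let $\cH$ be the space of $p$-tuples of formal Laurent series in $y=z-t_j$, with row-vector coefficients and finitely many negative powers at each order. Split it as $\cH_+\oplus\cH_-$. At $t_j$, the two parts have bases $e_ky^a$ and $e_ky^{-a-1}$, $a\ge0$. We assign both of these basis vectors to the vertex $(j,k)$ and give them the \emph{weight} $a+\frac12$. There are two natural subspaces of $\cH$.

The first, $\cG$, consists of the expansions $(r\mu_j)_j$, where $r$ is a rational row vector with poles only at the $t_j$ and $r(\infty)=0$. The principal parts of the $r\mu_j$ can be prescribed freely, and they determine $r$. So $\cG$ is the graph of a map $\cA:\cH_-\to\cH_+$. This map preserves $k$, and its entries are polynomials in $\beta$ and the $(t_j-t_{j'})^{-1}$.

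The second is $\cW=\cH_+\Phi$. As $\Phi_j=I+O(1/y)$, triangular elimination shows that $\cW$ is the graph of a map $\cB:\cH_+\to\cH_-$, which preserves $j$. By \eqref{eq:Rjump}, its entry from $e_ky^a$ to $e_ly^{-a'-1}$ is
\begin{equation}\label{eq:Bentry}
\frac{\Lambda_{jk}}{\Lambda_{jl}}\,L^{-a-a'-1}\times\big(\text{a polynomial in $\beta$ and the }(\eps_{k'}-\eps_{l'})^{-1}\big).
\end{equation}
Only finitely many entries occur at each order. Therefore
\[
\Theta=\det(1-\cB\cA),\qquad\cX=(1-\cB\cA)^{-1}\cB,
\]
and all the traces below are well defined as formal series.

Expand $\Theta$ by the Cauchy--Binet formula, as a sum over equally large sets of basis vectors in $\cH_+$ and $\cH_-$. Suppose that these sets contain $d^+_{jk}$ and $d^-_{jk}$ vectors of the vertex $(j,k)$, and put $\nu=d^+-d^-$. The term vanishes unless $\nu$ has zero row and column sums, because $\cB$ preserves $j$ and $\cA$ preserves $k$. By \eqref{eq:Bentry}, the term is proportional to $\Lambda^\nu$, and its order is the total weight of the two sets. That weight is an integer, and it is at least
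\[
\tfrac12\sum\big[(d^+_{jk})^2+(d^-_{jk})^2\big]\ge\tfrac12\,\nu\cdot\nu .
\]
Since $\frac12\nu\cdot\nu$ is an integer too,
\begin{equation}\label{eq:Theta}
\Theta=\sum_\nu\sum_{m\ge0}\theta_{\nu,m}(\beta)\,\Lambda^\nu L^{-\nu\cdot\nu/2-m},
\end{equation}
with polynomial coefficients and $\theta_{0,0}=1$. We define $P_m=\theta_{0,m}$. At order one, the two sets consist of $e_k$ and $e_ky^{-1}$ at a single vertex. The corresponding entries of $\cA$ and $\cB$ are $\mu_{jk}'(t_j)$ and $(\Xi^{(j)}_1)_{kk}/L$, and \eqref{eq:P1} follows from \eqref{eq:Xi1}.

We next relate $\Theta$ to $R$. The formal version of \eqref{eq:Rjump} says that each row of $(R_{\rm out}\mu_j)_j$ lies in $\cW$. Write the $k$th row of $R_{\rm out}$ as $e_k+r$, and let $\eta_k=(e_k\mu_j)_j\in\cH_+$. The principal part $x$ of $(r\mu_j)_j$ then satisfies $x=\cB(\eta_k+\cA x)$, so $x=\cX\eta_k$. Let $\sigma(x)$ be the coefficient of $1/z$ at infinity in the rational function belonging to $x$. Then the $k$th row of $R_1$ is $\sigma(\cX\eta_k)$.

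Let $Z$ be right multiplication by $-\ii Ez$. It has blocks $Z_{++}$, $Z_{--}$ and $Z_{+-}:\cH_-\to\cH_+$. Since $zr(z)-\sigma(x)$ vanishes at infinity,
\begin{equation}\label{eq:Ariccati}
(Z_{+-}+Z_{++}\cA-\cA Z_{--})x=-\ii\sum_k\eps_k\sigma_k(x)\,\eta_k .
\end{equation}
On the other hand, \eqref{eq:locODE} and \eqref{eq:watson} give
\[
\dot\Phi_j=\Big(\ii Ez+\frac{\Lambda_jb_j\one^T\Lambda_j^{-1}-\diag(b_j)}L\Big)\Phi_j-\Phi_j\,\ii Ez .
\]
The bracket is holomorphic in $y$. So $\dot x-Zx\in\cW$ whenever $x\in\cW$, and this means that
\[
\dot\cB=Z_{--}\cB-\cB Z_{++}-\cB Z_{+-}\cB .
\]
Insert this in $\dot\Theta/\Theta=-\tr\big(\cA(1-\cB\cA)^{-1}\dot\cB\big)$, and use $\cB\cA\cX=\cX-\cB$. By \eqref{eq:Ariccati} and \eqref{eq:Xi1},
\begin{equation}\label{eq:dTheta}
\begin{aligned}
\dot\Theta/\Theta&=\tr\big[\cX(Z_{+-}+Z_{++}\cA-\cA Z_{--})\big]-\tr(\cB Z_{+-})\\
&=-\ii\tr(ER_1)+\frac{\beta\cdot\beta}{2L}.
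\end{aligned}
\end{equation}
In view of \eqref{eq:HR}, this is the formal identity $H=\partial_L\ln(\cT\Theta)$.

It remains to pass from formal series to estimates. In the series for $\Theta$ and $R$, a term of order $m$ contains at most $m$ ratios $\Lambda_{jk}/\Lambda_{jl}$, so it is $O(L^{-3m/4})$. The dot does not increase this bound. Truncate the formal solution of \eqref{eq:Rjump} at order $N$. The quotient of the true $R$ by this truncation has jump $I+O(L^{-3(N+1)/4})$. By the small-norm theorem, $R_1$ agrees with its truncated series to the same accuracy.

Let $\Theta_N$ be the truncation of $\Theta$ at order $N$. Then \eqref{eq:dTheta} gives
\[
\partial_L\ln\frac D{\cT\,\Theta_N}=O(L^{-3(N+1)/4}).
\]
The logarithm tends to $0$ by \eqref{eq:lead}. Integrating from $L$ to infinity, we conclude that, for $N\ge1$ and small $c$,
\begin{equation}\label{eq:small}
D=\cT(c)\,\Theta_N\,\big(1+O(L^{(1-3N)/4})\big).
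\end{equation}

\section{Arbitrary jumps and the entropy}

Because \eqref{eq:small} holds to all orders, a crude bound on $D$ is enough to continue it to every $c$.

Let $\chi_j$ be multiplication by the indicator of a bounded interval $(t_j,t_{j+1})$. Let $\pi_k$ be the Fourier projection on a bounded interval $(L\eps_k,L\eps_{k+1})$. By \cite{KRD}, the number of eigenvalues $\lambda$ of $\chi_j\pi_k\chi_j$ in $(\eta,1-\eta)$ is at most $C\ln L\,\ln(1/\eta)$, for $L\ge2$ and $0<\eta<1/4$. The non-zero singular values of $[\chi_j,\pi_k]$ are the numbers $\sqrt{\lambda(1-\lambda)}$, each taken twice. Consequently
\begin{equation}\label{eq:schatten}
\tr\big|[\chi_j,\pi_k]\big|^\alpha\le C_\alpha\ln L,\qquad0<\alpha\le1 .
\end{equation}

For an array $a$ on the bounded cells, put $\Op(a)=\sum a_{jk}\chi_j\pi_k$. Its norm is bounded uniformly in $L$, and $K=\Op(g-1)$. By \eqref{eq:schatten}, the trace norm of $\Op(a)\Op(a')-\Op(aa')$ is $O(\ln L)$. Take $a=2\pi\ii c$. The derivative in $s$ of $\big(1+\Op(e^{sa}-1)\big)e^{-s\Op(a)}$ is
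\[
\big[\Op\big((e^{sa}-1)a\big)-\Op(e^{sa}-1)\Op(a)\big]e^{-s\Op(a)} .
\]
Hence $(1+K)e^{-\Op(a)}-1$ has trace norm $O(\ln L)$. Since $\tr\Op(a)=\ii L\omega$, we obtain
\begin{equation}\label{eq:crude}
|D(L)e^{-\ii L\omega(c)}|\le L^{C},\qquad L\ge2,
\end{equation}
uniformly on every compact set of $c$.

Let $\cU$ be the set of $c$ for which no $\beta_{jk}$ is a positive integer. It is open and connected, and it contains the small ball. The function
\[
F_N(c)=\big(D-\cT(c)\Theta_N\big)e^{-\ii L\omega(c)}
\]
is holomorphic in $\cU$. By \eqref{eq:T}, \eqref{eq:Lambda} and \eqref{eq:Theta}, the term $(\nu,m)$ of $\cT\Theta$ is an $L$-independent multiple of
\begin{equation}\label{eq:scale}
e^{\ii L\omega(c+n)}L^{-(\beta+\nu)\cdot(\beta+\nu)/2-m},\qquad\text{where }\nu=\beta(n).
\end{equation}
The real part of the exponent of $L$ is at most $\frac12\sum(\im\beta_{jk})^2$. Together with \eqref{eq:crude}, this gives $|F_N|\le C_NL^C$ on each compact subset of $\cU$, where the exponent $C$ \emph{does not depend on $N$}. On a small ball, \eqref{eq:small} gives $|F_N|\le C_NL^{1-3N/4}$.

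Apply Hadamard's three-circles theorem along a chain of balls. For each compact subset of $\cU$ there are then $\vartheta>0$ and $C$, both independent of $N$, such that $|F_N|\le C_NL^{C-\vartheta N}$ on that subset. Since $N$ is arbitrary,
\begin{equation}\label{eq:onU}
D\sim\cT(c)\,\Theta\qquad\text{locally uniformly in }\cU .
\end{equation}

To identify the terms, take $c$ such that no $\beta_{jk}$ is an integer and the exponents in \eqref{eq:scale} have distinct real parts. These $c$ are dense, since only countably many real hyperplanes are excluded. For such $c$, the functions \eqref{eq:scale} form an asymptotic scale, so the coefficients of an expansion in them are unique.

Now $D$ is unchanged when $c$ is replaced by $c+n$, and \eqref{eq:onU} holds at both points. Therefore the term $(\beta(n),m)$ of the expansion at $c$ equals the term $(0,m)$ of the expansion at $c+n$. The latter is
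\[
\cT(c+n)\,P_m\big(\beta(c+n)\big)L^{-m}.
\]
By continuity, this equality holds throughout $\cU$, which proves \eqref{eq:main} locally uniformly in $\cU$.

Finally, $D$ and all the terms of \eqref{eq:main} are entire in $c$. Every point outside $\cU$ is the centre of a small disc, in a complex line, whose boundary lies in $\cU$. The same is true of nearby translates of this disc. The maximum principle, applied to the remainder times $e^{-\ii L\omega}$, extends the estimate to those points. This proves the theorem.

\medskip
For the corollary, take $g=e^s$ on $\Omega\times\Omega'$ and $g=1$ elsewhere. Then $\beta_{jk}=(-1)^{j+k}s/2\pi\ii$, and the phases in \eqref{eq:T} cancel. For $|\im s|\le3$, put
\[
\phi(\lambda,s)=\ln\big(1+(e^s-1)\lambda\big)-s\lambda,
\]
\[
r_L(s)=\sum_\lambda\phi(\lambda,s)-\frac{s^2\ell}{2\pi^2}
-\frac{pq}2\ln\Big[G\Big(1+\frac{\ii s}{2\pi}\Big)G\Big(1-\frac{\ii s}{2\pi}\Big)\Big].
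\]
The function $r_L$ is holomorphic and vanishes to second order at $0$. By \eqref{eq:lead}, it is $O(L^{-1/2})$ on a fixed disc about $0$.

We use the integral representations
\[
-\lambda\ln\lambda-(1-\lambda)\ln(1-\lambda)=\int_{\mathbb R}\frac{\phi(\lambda,s)\,ds}{4\sinh^2(s/2)},\qquad
\int_{\mathbb R}\frac{s^2\,ds}{4\sinh^2(s/2)}=\frac{2\pi^2}3 .
\]
In the first, both sides vanish at $\lambda=0,1$ and have second derivative $-1/\lambda(1-\lambda)$. Its integrand is non-negative, so it may be summed over $\lambda$. Thus \eqref{eq:entropy} will follow once we show that $\int r_L(s)\sinh^{-2}(s/2)\,ds\to0$.

In the strip $|\im s|\le3$ we have
\[
|\phi(\lambda,s)|\le Ce^{|\re s|/4}\big(\lambda(1-\lambda)\big)^{1/5}.
\]
For $\lambda\le1/2$, this follows by expanding the logarithm when $\lambda e^{|\re s|}$ is small, and from $|\phi|\le C(1+|s|)$ otherwise. The case $\lambda>1/2$ follows from $\phi(1-\lambda,-s)=\phi(\lambda,s)$. By \eqref{eq:schatten} with $\alpha=2/5$, and the subadditivity of $\tr|\cdot|^\alpha$, we have $\sum(\lambda(1-\lambda))^{1/5}=O(\ln L)$. Hence
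\[
|r_L(s)|\le C\,|\cosh(s/4)|\ln L\qquad\text{throughout the strip}.
\]
The range $|s|>\frac32\ln\ln L$ therefore contributes $O((\ln L)^{-1/8})$ to the integral.

For the remaining real $s$, apply the two-constants theorem to $r_L(s)/\cosh(s/4)$ in the strip with the disc removed. Seen from $s$, the disc has harmonic measure at least $\kappa e^{-\pi|s|/6}\ge\kappa(\ln L)^{-\pi/4}$, for some $\kappa>0$. This gives
\[
|r_L(s)|\le C\cosh(s/4)\,\ln L\;\exp\big(-\tfrac\kappa2(\ln L)^{1-\pi/4}\big).
\]
On the disc itself, $r_L(s)=O(s^2L^{-1/2})$. The integral therefore tends to $0$, which proves the corollary.

\end{document}
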